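\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\hE}{\hat{\mathbb E}}
\newcommand{\hP}{\hat{\mathbb P}}
\newcommand{\C}{\mathcal C}
\newcommand{\dd}{\mathsf d}
\newcommand{\db}{\bar{\mathsf d}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fM}{\mathfrak M}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}

\title{The Alexander--Orbach conjecture fails for long-range\\ percolation just below the upper critical dimension}
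\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For critical long-range Bernoulli percolation on $\Z^d$, $1\le d\le5$, with kernel $|x|^{-d-\alpha}$ and $\eps=3\alpha-d$ small and positive, we prove that the upper and lower spectral dimensions of the incipient infinite cluster are almost surely $\frac43-\frac{\eps}{18d}+o(\eps)$. The Alexander--Orbach value $4/3$ is therefore wrong immediately below the upper critical dimension. We also find the volume growth exponents of the chemical and resistance metrics to first order in $\eps$. At the upper critical dimension $\eps=0$, the return probability of the walk at time $s$ is $s^{-2/3}(\log s)^{1/36+o(1)}$. No spread-out assumption is made.
\end{abstract}

\tableofcontents

\section{Introduction}

Let a simple random walk move on a very large critical percolation cluster. Alexander and Orbach \cite{AO} conjectured in 1982 that its return probability at time $s$ decays like $s^{-2/3}$ in every dimension, so that the cluster has \emph{spectral dimension} $4/3$. In high dimensions this is a theorem of Kozma and Nachmias \cite{KN}. The reason is that a large cluster then looks like a critical branching random walk. This picture has recently been made precise: Cabezas, Croydon, Fribergh and Kawamoto \cite{CCFK}, building on \cite{CCHS}, and Blanc-Renaudie and Hutchcroft \cite{BRH} proved convergence to super-Brownian motion.

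Below the upper critical dimension the cluster is expected to have loops at every scale, and the conjecture is believed to be false. The predicted discrepancy is small, about one percent in the plane, and to our knowledge it has not been established for any translation-invariant Bernoulli percolation on $\Z^d$.

Our first theorem disproves the conjecture for long-range percolation, whose effective dimension can be tuned continuously. The second gives the corresponding corrections to the chemical and resistance metrics, and the third treats the upper critical dimension itself. The tree sums that describe the high-dimensional cluster in \cite{CCFK,CCHS} are the leading term of our analysis. The results come from the next term.

\subsection{Main results}

Fix $d\in\{1,\dots,5\}$ and put
\[
\alpha=\frac{d+\eps}{3},\qquad \eps\ge0 .
\]
Each pair $\{x,y\}\subset\Z^d$ is an open edge, independently, with probability $1-\exp(-\beta|x-y|^{-d-\alpha})$, where $|\cdot|$ is the Euclidean norm. Let $\beta_c$ be the critical value and $\C$ the cluster of the origin.

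An \emph{incipient infinite cluster (IIC) measure} is any weak limit point, as $N\to\infty$, of the law of $\C$ under $\bP_{\beta_c}(\,\cdot\mid|\C|\ge N)$. The topology is the local one: two graphs are close when their balls of large radius around $0$ coincide. Limit points exist (Section~\ref{sec:rw}), and the theorems apply to all of them. Given $\C$, let $p_s$ be the probability that the simple random walk on $\C$, started at $0$ and jumping at rate one, is at $0$ at time $s$.

\begin{theorem}[Failure of the Alexander--Orbach conjecture]\label{thm:AO}
For every $\zeta>0$ there is $\eps_0>0$ such that the following holds for $0<\eps<\eps_0$. Under every IIC measure, almost surely,
\[
\left|\frac{-2\log p_s}{\log s}-\Bigl(\frac43-\frac{\eps}{18d}\Bigr)\right|\le\zeta\eps
\qquad\text{for all large }s .
\]
In particular, for all small $\eps>0$, $\limsup_{s\to\infty}(-2\log p_s/\log s)<4/3$ almost surely.
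\end{theorem}

Let $B_{\rm ch}(k)$ and $B_{\rm res}(k)$ be the open balls of radius $k$ around $0$ in $\C$ for the graph distance and for the (free) effective resistance. On the IIC of a regular tree both have about $k^2$ vertices.

\begin{theorem}[Intrinsic volume growth]\label{thm:vol}
For every $\zeta>0$ there is $\eps_0>0$ such that, for $0<\eps<\eps_0$ and under every IIC measure, almost surely for all large $k$,
\[
\left|\frac{\log|B_{\rm ch}(k)|}{\log k}-\Bigl(2-\frac{3\eps}{8d}\Bigr)\right|\le\zeta\eps,
\qquad
\left|\frac{\log|B_{\rm res}(k)|}{\log k}-\Bigl(2-\frac{\eps}{4d}\Bigr)\right|\le\zeta\eps .
\]
\end{theorem}

Thus the two metrics, which are asymptotically proportional in high dimensions \cite{BRH}, have different exponents here.

\begin{theorem}[The upper critical dimension]\label{thm:log}
Let $\eps=0$. Under every IIC measure,
\[
p_s=\frac{(\log s)^{1/36+o(1)}}{s^{2/3}},\qquad
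|B_{\rm ch}(k)|=\frac{k^2}{(\log k)^{1/8+o(1)}},\qquad
|B_{\rm res}(k)|=\frac{k^2}{(\log k)^{1/12+o(1)}},
\]
where each $o(1)$ tends to $0$ in probability as $s,k\to\infty$.
\end{theorem}

\subsection{Discussion on the dimension}

For $\alpha<2$ the effective dimension of the model is $d_{\rm eff}=2d/\alpha$, which equals $6$ at $\eps=0$. In this variable the spectral dimension in Theorem~\ref{thm:AO} is
\[
\frac43-\frac{6-d_{\rm eff}}{108}+o(6-d_{\rm eff}),
\]
for each $d$. The restriction $d\le5$ ensures that $\alpha<2$.

The results have two limitations. They say nothing about the nearest-neighbour model in dimensions $2\le d\le5$, which has no small parameter. Also, for fixed $\eps>0$ we bound the upper and lower exponents without proving that they are equal.

\subsection{Related work}

\emph{The ant in the labyrinth.} Kesten \cite{Kes} began the rigorous study of the walk. The value $4/3$ was proved for trees in \cite{BK}, for spread-out oriented percolation above six spatial dimensions in \cite{BJKS}, and for high-dimensional percolation in \cite{KN}; see \cite{HHH} for long-range models in the mean-field regime. Scaling limits of the walk are studied in \cite{BACF,RW} in high dimensions and in \cite{DMMY} in the plane. The closest result in the opposite direction is that of J\'arai and Nachmias \cite{JN}. They showed that the resistance across the space-time trace of a critical branching random walk is polynomially sublinear in spatial dimension at most five. For percolation such a bound would not suffice. The volume exponent also changes below the upper critical dimension, and the two changes push the spectral dimension in opposite directions, so both must be computed.

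\emph{Critical long-range percolation.} We use the renormalization scheme of Hutchcroft \cite{H1,H2,H3}, in which edges are added in order of their range and one follows the moments of the cluster. The tree asymptotics for positions in Proposition~\ref{prop:one}, the use of Harris' inequality in Lemma~\ref{lem:basic}, and the second-order analysis of the volume at $\eps=0$ originate in those papers. The volume exponent $(d+\alpha)/2$ below the upper critical dimension is a subject of \cite{H2}. The only statement we import from them is Theorem~\ref{thm:H} below. The rest is proved here, since we need it uniformly in $\eps$ and jointly with the intrinsic metrics. The main new work is the control of those metrics to second order.

\emph{Predictions from physics.} For short-range percolation in dimension $6-e$, non-rigorous field theory gives, to first order, $2-\eta=2+e/21$ and $1/\nu=2-5e/21$. It also gives the resistance exponent $2-4e/21$ \cite{HKL} and the chemical exponent $2-e/6$ \cite{CG,Jan}. The distances of the last three numbers from the first are in the ratio $\frac12:\frac5{12}:\frac38$. Our model is in a different universality class, but the constants $\frac5{12}$ and $\frac38$ reappear in \eqref{eq:b}.

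\subsection{The cut-off model and the key formulas}\label{sec:key}

Let edges arrive between $x$ and $y$ at the points of a Poisson process on $\{r\ge|x-y|\}$ with intensity $\beta(d+\alpha)r^{-d-\alpha-1}dr$, independently for different pairs. Let $\omega_r$ be the simple graph formed by the arrivals up to scale $r$. Then $\omega_\infty$ is the original model, and $\omega_r$ has kernel $(|x|^{-d-\alpha}-r^{-d-\alpha})_+$. With $B_r=\{x\in\Z^d:|x|\le r\}$, define a clock $t$ and a remaining mass $m$ by
\[
dt=\beta(d+\alpha)r^{-d-\alpha-1}|B_r|\,dr,\qquad m(r)=t(\infty)-t(r)\sim\text{const}\cdot r^{-\alpha}.
\]
In this clock the edge $\{x,y\}$ arrives at rate $J(x-y)$, where $J=J_r$ is the uniform law on $B_r$. A prime on a function of the scale denotes its right derivative in $t$.

Let $\dd$ be either the graph distance or the effective resistance in $\omega_r$. Write $S_p=\E|\C|^{p-1}$ and $\chi=S_2$, computed in $\omega_r$. When $\chi<\infty$, define a size-biased law for the cluster and a marked point $z$ by $\hE[F]=\chi^{-1}\E\sum_{z\in\C}F(\C,z)$. The mass scale, the distance scale and their normalized versions are
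\[
n=\hE|\C|=\frac{S_3}{\chi},\qquad \ell=\hE\,\dd(0,z),\qquad V=\frac{n}{\chi^2},\qquad Z=\frac{\ell}{\chi}.
\]
For a branching random walk, $V$ and $Z$ would tend to positive constants. The interaction is measured by
\[
\gamma=\frac{n^2}{\chi r^d},
\]
which is roughly the inverse of the number of large clusters in $B_r$. We show that, when $\gamma$ is small, there is $I>0$ of order one such that
\begin{equation}\label{eq:b}
(\log V)'\approx-6I\gamma\chi,\qquad(\log Z)'\approx-6\,b\,I\gamma\chi,\qquad
b=\begin{cases}3/8&\text{(graph distance)},\\ 5/12&\text{(resistance)}.\end{cases}
\end{equation}
At criticality $\chi\asymp r^\alpha$, so $\gamma\asymp V^2r^\eps$. The first formula then keeps $\gamma$ of order $\eps$, which forces $V\asymp r^{-\eps/2}$. The second gives $Z\approx V^b$, and hence $\ell\approx n^{1/2}V^{b-1/2}$. The Alexander--Orbach value corresponds to $\ell\approx n^{1/2}$ for the resistance. It fails because $5/12\ne1/2$.

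To start the flow at a small value of $\gamma$ we use the following result.

\begin{theorem}[Hutchcroft \cite{H1,H3}]\label{thm:H}
Let $d=3\alpha<6$ and $\beta=\beta_c$. As $r\to\infty$, $\chi(r)m(r)\to1$, and $S_p(r)\asymp r^\alpha\bigl(r^{2\alpha}/\sqrt{\log r}\,\bigr)^{p-2}$ for each integer $p\ge2$.
\end{theorem}

Section~\ref{sec:flow} sets up the flow, and Section~\ref{sec:tail} bounds the upper tail of $\dd$. Section~\ref{sec:trees} proves \eqref{eq:b}. Section~\ref{sec:crit} applies it at $\beta_c$, and Section~\ref{sec:rw} deduces the theorems.

\subsection{Notation}

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if this holds in both directions. Unless stated otherwise, constants depend only on $d$ and on the order of any moment involved, and not on $\eps$, $\beta$ or $r$. The symbol $\sum^*$ denotes a sum over all the lattice points in a translation-invariant expression, with one point fixed at $0$. We put $\tau(x)=\bP(0\lra x)$ and $\db=\dd+1$.

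We use the Harris and BK inequalities freely \cite{Grim}. We also use standard facts about the finite-range model $\omega_r$ \cite{AN}: the set of parameters where $\chi<\infty$ is open, and on it each $S_p$ is continuous and bounded in terms of $\chi$. These facts justify differentiating the sums below term by term.

\section{The flow in the cut-off}\label{sec:flow}

This section derives exact equations for connection functions weighted by distances. It then gives moment bounds that hold as long as the flow stays near the mean-field one. We use exponential weights because $e^{-\lambda\dd(x,y)}\mathbf 1\{x\lra y\}$ is increasing in the configuration, whereas $\dd(x,y)\mathbf 1\{x\lra y\}$ is not.

\subsection{Connection functions and their derivatives}

Let $X=(x_1,\dots,x_p)$ be a tuple of points equipped with weights $\lambda_{ij}=\lambda_{ji}\ge0$. Set
\[
w_X=\mathbf 1\{X\text{ lies in one cluster}\}\exp\Bigl(-\sum_{i<j}\lambda_{ij}\dd(x_i,x_j)\Bigr),\qquad\tau(X)=\E w_X .
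\]
Both metrics decrease when edges are added, so $w_X$ is increasing. We write $\tau_0(X)$ when all weights vanish, and $XY$ for the concatenation of tuples. A superscript $A$ refers to percolation with the vertices of $A$ deleted, and $\tau^A(X)=0$ if $X$ meets $A$.

Let $\tau(X|Y)$ be the expectation of $w_Xw_Y$ on the event that the two clusters are different, and define $\tau(X_1|X_2|X_3)$ likewise. Put
\begin{align*}
D(X|Y)&=\tau(X)\tau(Y)-\tau(X|Y),\\
T(X_1|X_2|X_3)&=D(X_1|X_3)\tau(X_2)+\tau(X_1)D(X_2|X_3)-\bigl[\tau(X_1|X_2)\tau(X_3)-\tau(X_1|X_2|X_3)\bigr].
\end{align*}

\begin{lemma}\label{lem:basic}
We have $0\le D(X|Y)\le\tau_0(XY)$, also after deleting any set of vertices. Moreover,
\begin{equation}\label{eq:Tdom}
|T(X_1|X_2|X_3)|\le\tau_0(X_1X_3)\tau_0(X_2)+\tau_0(X_1)\tau_0(X_2X_3).
\end{equation}
\end{lemma}

\begin{proof}
Conditioning on the cluster $A$ of $x_1$ gives
\begin{equation}\label{eq:Dcond}
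D(X|Y)=\E\bigl[w_X\,(\tau(Y)-\tau^A(Y))\bigr]\ge0 .
\end{equation}
By Harris' inequality, $\tau(X)\tau(Y)\le\E[w_Xw_Y]\le\tau(X|Y)+\tau_0(XY)$. Conditioning on the cluster $A$ of $X_1$, the bracket in the definition of $T$ equals
\[
\E\Bigl[w_{X_1}\Bigl(\tau^A(X_2)\bigl(\tau(X_3)-\tau^A(X_3)\bigr)+D^A(X_2|X_3)\Bigr)\Bigr].
\]
So $T$ is a difference of two nonnegative terms, each bounded by the right side of \eqref{eq:Tdom}.
\end{proof}

The bounds on $D$ remain valid, with the same proof, when the exponentials are replaced by any increasing $[0,1]$-valued functions of the clusters.

A new edge $\{u,v\}$ can change $w_X$ in two ways. It may join two clusters that divide $X$ into nonempty parts $X_1$ and $X_2$. Both metrics are additive across such an edge, so afterwards $w_X=e^{-\lambda(X_1,X_2)}w_{X_1u}w_{X_2v}$. Here $\lambda(X_1,X_2)$ is the total weight between the parts, the pair $(x_i,u)$ has weight $\sum_{j\in X_2}\lambda_{ij}$, and similarly for $v$. Alternatively, the edge may fall inside the cluster $A$ containing $X$. This increases $w_X$ at a rate $L_X$, which is a function of $A$ with $0\le L_X\le|A|^2/|B_r|$; we set $L_X=0$ if $X$ is not connected. Hence, summing over unordered partitions,
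\begin{equation}\label{eq:flow}
\tau(X)'=\sum_{\{X_1,X_2\}}e^{-\lambda(X_1,X_2)}\sum_{u,v}J(u-v)\,\tau(X_1u|X_2v)+\E L_X .
\end{equation}
The function $\tau(X|Y)$ changes in the same ways, and it also decreases when an edge joins the two clusters. Subtracting its derivative from that of $\tau(X)\tau(Y)$ gives
\begin{equation}\label{eq:Dflow}
D(X|Y)'=\sum_{u,v}J(u-v)\,\tau(Xu|Yv)+\Phi(X,Y)+\Phi(Y,X),
\end{equation}
where $u$ and $v$ carry no weight in the first term, and
\begin{align*}
\Phi(X,Y)={}&\sum_{\{X_1,X_2\}}e^{-\lambda(X_1,X_2)}\sum_{u,v}J(u-v)\Bigl[D(X_1u|Y)\tau(X_2v)+\tau(X_1u)D(X_2v|Y)\\
&\hspace{13em}-T(X_1u|X_2v|Y)\Bigr]+\E\bigl[L_X(\tau(Y)-\tau^A(Y))\bigr].
\end{align*}
By \eqref{eq:Dcond} and Lemma~\ref{lem:basic}, the last term lies between $0$ and $|B_r|^{-1}\sum_{u,v}\tau_0(XuvY)$.

The flows of $\chi$, $V$ and $Z$ can be written with two random variables. The first is the loss of susceptibility caused by deleting $\C$:
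\[
\fa=\fa(\C),\qquad\fa(A)=\sum_{y,y'}J(y)\bigl(\tau_0(yy')-\tau_0^A(yy')\bigr).
\]
The second is the rate at which new loops shorten $\dd=\dd(0,z)$:
\[
\mathcal L=\frac12\sum_{u,v\in\C}J(u-v)\bigl(\dd(0,z)-\dd^{+uv}(0,z)\bigr)\le\frac{|\C|^2}{|B_r|}\,\dd ,
\]
where $\dd^{+uv}$ is the metric after opening $\{u,v\}$. By \eqref{eq:flow} and \eqref{eq:Dcond},
\[
\chi'=\chi^2-\chi\hE\fa,\qquad S_3'=3\chi S_3-3\chi\hE[|\C|\fa].
\]
The same reasoning gives $(\chi\ell)'=2\chi\hE[\dd\,(\chi-\fa)]+\chi'-\chi\hE\mathcal L$. Therefore
\begin{equation}\label{eq:VZ}
(\log V)'=-3\hE\Bigl[\Bigl(\frac{|\C|}n-1\Bigr)\fa\Bigr],\qquad
(\log Z)'=-2\hE\Bigl[\Bigl(\frac{\dd}\ell-1\Bigr)\fa\Bigr]-\frac{\hE\mathcal L}{\ell}+\frac{\chi'}{\chi\ell}.
\end{equation}

\subsection{Regular scales}

Set $\delta=|B_r|^{-1}\bigl(S_4/\chi^2+S_5/(\chi S_3)\bigr)$. By Lemma~\ref{lem:basic},
\begin{equation}\label{eq:first}
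1-\delta\le\frac{\chi'}{\chi^2}\le1,\qquad1-\delta\le\frac{S_3'}{3\chi S_3}\le1 .
\end{equation}
Let $\beta_0$ be the critical value at $\eps=0$. By Theorem~\ref{thm:H} we can fix $r_0=r_0(d)\ge2$ such that
\begin{equation}\label{eq:reg}
\tfrac12\le\chi m\le2,\qquad\delta\le\tfrac1{100}
\end{equation}
hold strictly at $(\eps,\beta)=(0,\beta_0)$ for all $r\ge r_0$. From now on $0\le\eps\le1/10$, so that $\alpha\le1.7$, and $\beta_0/2\le\beta\le2\beta_0$.

\begin{defn}
A scale $r\ge r_0$ is \emph{regular} for $(\eps,\beta)$ if \eqref{eq:reg} holds throughout $[r_0,r]$.
\end{defn}

We often compare a regular scale $r$ with an earlier scale $r_-\ge r_0$. Quantities at $r_-$ carry the subscript $-$, and $M=\chi/\chi_-\asymp(r/r_-)^\alpha$. Integrating \eqref{eq:first} gives
\begin{equation}\label{eq:growth}
\exp\int_{r_-}^r\chi\,dt\le M^{1.02},\qquad M^{1.9}\le\frac n{n_-}\le M^{2.1}.
\end{equation}

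\begin{lemma}[Moment bounds]\label{lem:mom}
At regular scales, for every integer $q\ge1$, every $R\ge r_0$ and every $y\in\Z^d$,
\begin{equation}\label{eq:mom}
\hE|\C|^q\lesssim n^q,\qquad\hE|z|^q\lesssim r^q,\qquad\sum_{x\in y+B_R}\tau(x)\lesssim R^\alpha .
\end{equation}
In particular $\delta\asymp\gamma\asymp g$, where $g:=V^2r^\eps$, and $|(\log V)'|\lesssim g\chi$.
\end{lemma}

\begin{proof}
Suppose that $Y'\le j\chi Y+C\chi W$, and that $W/W_-\gtrsim M^{j'}$ for some $j'>1.02j$. Then Gronwall's inequality and \eqref{eq:growth} give $Y\lesssim W$, provided this holds at $r_0$. At $r_0$ all the moments in question are bounded, because $\chi\le2/m$.

For $p\ge4$, \eqref{eq:flow} and induction on $p$ give $S_p'\le p\chi S_p+C\chi^2n^{p-2}$. Since $1+1.9(p-2)>1.02p$, we get $S_p\lesssim\chi n^{p-2}$. Next, $\tau'\le\tau*J*\tau$. Let $Y_q=\sum_x(x\cdot e_1)^{2q}\tau(x)$. Odd moments vanish, so induction on $q$ gives $Y_q'\le2\chi Y_q+C\chi^2r^{2q}$. Since $1+2q/\alpha>2.04$, we get $Y_q\lesssim\chi r^{2q}$.

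The third bound is trivial if $R\ge r$. Otherwise integrate $\tau'\le\chi^2/|B_r|$ from scale $R$ to obtain $\tau(x)\le\tau_R(x)+CR^{\alpha-d}$, and sum. The last assertions follow from \eqref{eq:first}, $S_4\ge\chi n^2$ and $\chi\asymp r^\alpha$.
\end{proof}

When comparing $r_-$ with $r$, call the arrivals up to $r_-$ \emph{old} and the later ones \emph{new}. In applications of the BK inequality we regard old and new edges as distinct independent edges. The intensity $J_+$ of the new edges has total mass at most $m_-$, and it is a mixture of uniform laws on balls of radius at least $r_-$. Let
\[
\Gamma_0=\mathbf 1_{\{0\}}+J_+*\tau,\qquad\Gamma=J_++J_+*\tau*J_+ .
\]
The kernel $\Gamma_0$ bounds the probability of a path that is trivial or starts with a new edge. The kernel $\Gamma$ does so for a path that starts and ends with new edges. By \eqref{eq:reg} and \eqref{eq:mom},
\begin{equation}\label{eq:Gamma}
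\|\Gamma_0\|_1\lesssim M,\qquad\|\Gamma\|_1\lesssim\frac M{\chi_-},\qquad\|\Gamma\|_\infty\lesssim\frac{m_-}{r_-^d}\lesssim\frac1{n_-^2}.
\end{equation}

\subsection{Two fluctuation estimates}

The first estimate says that increasing sums over clusters fluctuate no more than Poisson sums.

\begin{lemma}\label{lem:poisson}
Let $\Xi=\sum_X\phi(X)w_X$, with $\phi\ge0$ finitely supported. Write $\Xi=\sum_AF(A)$, where $F(A)$ collects the tuples contained in the cluster $A$, and let $\nu_k=\E\sum_AF(A)^k$. Then
\[
\operatorname{Var}\Xi\le\nu_2,\qquad\E(\Xi-\E\Xi)^4\le3\nu_2^2+\nu_4 .
\]
\end{lemma}

\begin{proof}
Given that a finite graph $A$ is a cluster, $\Xi-F(A)$ is distributed as $\Xi$ with $A$ deleted, so it is stochastically smaller than $\Xi$. Put $\bar\Xi=\Xi-\E\Xi$. For increasing $h$ it follows that
\[
\E[\bar\Xi\,h(\bar\Xi)]\le\sum_A\bP(A\text{ is a cluster})\,F(A)\,\E\bigl[h(\bar\Xi+F(A))-h(\bar\Xi)\bigr].
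\]
Take $h(x)=x$ and then $h(x)=x^3$.
\end{proof}

\begin{lemma}\label{lem:loss}
At regular scales, $\hE\fa^q\lesssim(\gamma\chi)^q$ for every integer $q\ge1$.
\end{lemma}

\begin{proof}
We use the argument of the Garsia--Neveu lemma \cite{Gar}. Explore $\C$ from $0$, at each step choosing a discovered vertex and revealing all its edges. Let $A_i$ be the set of vertices treated in the first $i$ steps, and $\mathcal F_i$ the information revealed. Then $a_i=\fa(A_i)$ increases from $0$ to $\fa$, and $a_{i+1}$ is $\mathcal F_i$-measurable.

Let $\Xi^A=\sum_yJ(y)|\C_y^A|$, where $\C_y^A$ is the cluster of $y$ after deleting $A$. The edges off $A_i$ are independent of $\mathcal F_i$, so $\E[\Xi^{A_i}\mid\mathcal F_i]=\chi-a_i$, and likewise at the end of the exploration. Also $\Xi^{A_i}-\Xi^{\C}\le Y:=|\C|^2/|B_r|$. Thus $\E[\fa-a_i\mid\mathcal F_i]\le\E[Y\mid\mathcal F_i]$, and for $p\ge2$,
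\[
\E\fa^p\le p\,\E\sum_{i\ge0}(a_{i+1}^{p-1}-a_i^{p-1})(\fa-a_i)\le p\,\E[Y\fa^{p-1}].
\]
H\"older's inequality gives $\E\fa^p\le p^p\,\E Y^p\lesssim(\chi/n)(\gamma\chi)^p$. Finally, $\chi\hE\fa^q\le(S_3\,\E\fa^{2q})^{1/2}$.
\end{proof}

\section{Upper tails for the intrinsic distances}\label{sec:tail}

To use the mean $\ell$ as a length scale, we must rule out that it is dominated by rare clusters. The BK inequality does not apply directly, since being connected at a large distance is not an increasing event. We instead cut a connection into old clusters. A large distance then requires either one very long piece, which is handled by induction on the scale, or two long pieces far apart, which are nearly independent.

We do not yet know that $\ell$ grows regularly, so we first work with
\[
\ell^*(r)=\sup_{r_0\le r_-\le r}\ell(r_-)\bigl(\chi(r)/\chi(r_-)\bigr)^{0.95}.
\]
Then $\ell^*\gtrsim\chi^{0.95}$ and $\ell^*\ge M^{0.95}\ell^*_-$.

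\begin{lemma}\label{lem:upper}
At regular scales, $f_r(x):=\hP(\db>x\ell^*)\lesssim x^{-3/2}$ for all $x\ge1$.
\end{lemma}

\begin{proof}
Fix a regular scale $\bar r$. Let $N$ be the supremum of $x^{3/2}f_r(x)$ over $x\ge1$ and $r\in[r_0,\bar r]$. It is finite because $\db\le|\C|$. It suffices to show that $x^{3/2}f_r(x)\le C+N/2$ when $x$ exceeds a large constant.

Put $M=x^{1/100}$. If $\chi(r)<M\chi(r_0)$, then $n\lesssim M^3$, and so $f_r(x)\lesssim n^2/x^2\lesssim x^{-3/2}$. Otherwise choose $r_-$ with $\chi=M\chi_-$.

If $0\lra z$, there are distinct old clusters $A_1,\dots,A_k$ and points $a_i,b_i\in A_i$ such that $a_1=0$, $b_k=z$, and each $\{b_i,a_{i+1}\}$ is a new edge. By monotonicity and the triangle inequality,
\[
\db(0,z)\le\sum_{i=1}^k\db_-(a_i,b_i).
\]
Call $i$ \emph{long} if $\db_-(a_i,b_i)>H:=xM^{-2}\ell^*_-$, and put $R=M^{0.05}r_-$. If $\db(0,z)>x\ell^*$, then one of the following holds:
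\begin{enumerate}[label=(\alph*),nosep]
\item $k>M^2$;
\item for some $i$, more than $M^{0.15}$ of the points $a_j$ with $j>i$ lie in $a_i+B_R$;
\item for some $i$, $\db_-(a_i,b_i)>\frac14xM^{0.8}\ell^*_-$;
\item there are long indices $i<j$ with $|a_i-a_j|>R$.
\end{enumerate}
Indeed, otherwise the long indices contribute at most $\frac12xM^{0.95}\ell^*_-$ to the sum, and the others at most $x\ell^*_-$. In each case we bound the probability that such a chain exists, summed over $z$ and divided by $\chi$. Let $q$ be a large integer.

\emph{Cases (a) and (b).} Count the $q$-tuples of new edges that lie in order on a self-avoiding open path from $0$ to $z$. By the BK inequality their expected number, summed over $z$, is at most $\chi(m_-\chi)^q\lesssim\chi M^q$. In case (a) there are at least $cM^{2q}$ of them, so this case contributes $O(M^{-q})$. In case (b), count instead the choices of $a_i$ and of $q$ later new edges ending in $a_i+B_R$. The point $a_i$ costs a factor $O(M)$. By \eqref{eq:mom}, each later edge costs $O(m_-R^\alpha)=O(M^{0.1})$. This case therefore contributes $O(M^{1+0.1q-0.15q})$.

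\emph{Case (c).} Condition on $A_i$. The connections from $a_i$ to $0$ and from $b_i$ to $z$ are disjoint and use no old edge touching $A_i$, so each is bounded by $\Gamma_0$. The contribution is
\[
\lesssim M\,f_{r_-}\bigl(\tfrac14xM^{0.8}\bigr)\lesssim NM^{-0.2}x^{-3/2}.
\]

\emph{Case (d).} Let $E(a,b)$ be the event that $a$ and $b$ are in the same old cluster and $\db_-(a,b)>H$. It is the difference of two increasing events. Condition on the old cluster of $a$, bound the larger of the two events for $(a',b')$ by monotonicity, and apply Lemma~\ref{lem:basic} to the smaller one. This gives, at scale $r_-$,
\[
\bP\bigl(E(a,b),\,E(a',b'),\,a\not\lra a'\bigr)\le\bP(E(a,b))\,\bP(E(a',b'))+\tau_0(aba'b').
\]
Given both old clusters, the three remaining connections have probability at most $\Gamma_0(a)\Gamma(a'-b)\Gamma_0(z-b')$. We now sum using \eqref{eq:Gamma}. By Markov's inequality $\sum_b\bP(E(a,b))\lesssim\chi_-M^2/x$, so the product term contributes $O(M^6x^{-2})$. By \eqref{eq:mom} and Cauchy--Schwarz,
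\[
\sums\tau_0(aba'b')\,\mathbf 1\{|a-a'|>R\}\lesssim\chi_-n_-^2M^{-q},
\]
so the other term contributes $O(M^{1-q})$.

For $q$ large the four contributions total at most $(C+CNM^{-0.2})x^{-3/2}$, as required.
\end{proof}

Call a regular scale \emph{settled} if $\ell^*\le2\ell$. At settled scales, Lemma~\ref{lem:upper} gives the first of the bounds
\begin{equation}\label{eq:settled}
\hE(\dd/\ell)^{4/3}\lesssim1,\qquad|(\log Z)'|\lesssim(\gamma+\ell^{-1})\chi .
\end{equation}
The second follows from the first by \eqref{eq:VZ}, H\"older's inequality, and Lemmas~\ref{lem:mom} and~\ref{lem:loss}.

\section{Tree asymptotics to second order}\label{sec:trees}

We now prove \eqref{eq:b}. As $\gamma\to0$, the equations \eqref{eq:flow} close, and their solution is a sum over binary trees. The equations \eqref{eq:Dflow} close as well, because $T$ is essentially a third cumulant and is negligible by Lemma~\ref{lem:poisson}. Their solution is the same sum restricted to trees that separate $X$ from $Y$. Every term in \eqref{eq:VZ} then reduces to one of two integrals, and one of the two cancels.

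\subsection{Vanishing sequences and tree sums}

A \emph{vanishing sequence} consists of parameters $(\eps_j,\beta_j)$ and regular scales $r_j$ such that
\[
\eps_j\to0,\qquad r_j\to\infty,\qquad\gamma_j\to0,\qquad\chi_jm_j\to\kappa\in[\tfrac12,2].
\]
The subscript $j$ denotes evaluation at $r_j$. The sequence is \emph{settled} if in addition $\gamma_j\ell_j\to\infty$ and, for each $\rho\in(0,1)$, all scales in $[\rho r_j,r_j]$ are settled for large $j$. In this section, statements about distances are made for settled sequences. For other sequences all weights $\lambda$ are zero.

Consider the scale $\rho r_j$, with $\rho\in(0,1]$. We measure positions in units of $r_j$, distances in units of $\ell_j$, and $t$ in units of $1/\chi_j$. In the limit $\alpha=d/3$ and $dt=\kappa\alpha\rho^{-\alpha-1}d\rho$. By \eqref{eq:growth}, $\gamma(\rho r_j)\to0$ locally uniformly in $\rho$. Hence \eqref{eq:first} and \eqref{eq:settled} give
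\begin{equation}\label{eq:mu}
\frac{\chi(\rho r_j)}{\chi_j}\to\frac1\mu,\qquad\frac{n(\rho r_j)}{n_j}\to\frac1{\mu^2},\qquad\frac{\ell(\rho r_j)}{\ell_j}\to\frac1\mu,\qquad\mu=1+\kappa(\rho^{-\alpha}-1).
\end{equation}
Let $U$ be the uniform probability density on the unit ball of $\R^d$. Define
\[
\psi_\rho(k)=\int_0^\rho\bigl(1-\hat U(\sigma k)\bigr)\kappa\alpha\sigma^{-\alpha-1}d\sigma,\qquad
G_\rho(k,\lambda)=\frac1{\mu+\psi_\rho(k)+\lambda}.
\]
The integral converges because $\alpha<2$. Since $\mu'=-1$, we have $G_\rho'=\hat U(\rho k)G_\rho^2$.

Give the points of a $p$-tuple $X$ momenta $k_1,\dots,k_p\in\R^d$ with sum zero, and weights $\lambda_{ii'}/\ell_j$. Let $\mathbb T(X)$ be the set of trees whose leaves are labelled by the entries of $X$ and whose other vertices have degree three. For an edge $e$ of such a tree, let $k_e$ be the total momentum on one side of $e$, and $\lambda_e$ the sum of $\lambda_{ii'}$ over the pairs separated by $e$. The \emph{value} of the tree is $\prod_eG_\rho(k_e,\lambda_e)$.

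\subsection{One cluster}

\begin{proposition}\label{prop:one}
Along a vanishing sequence, at scale $\rho r_j$ and for every $p\ge2$,
\[
\frac1{\chi_jn_j^{p-2}}\sums e^{i\sum k_i\cdot x_i/r_j}\,\tau(X)\longrightarrow\sum_{\mathbb T(X)}\prod_eG_\rho(k_e,\lambda_e).
\]
\end{proposition}

\begin{proof}
In \eqref{eq:flow}, replace $\tau(X_1u|X_2v)$ by $\tau(X_1u)\tau(X_2v)$ and drop $\E L_X$. After summation the error is $O(S_{p+2}/|B_r|)=O(\gamma\chi^2n^{p-2})$, which vanishes in our units. Also $e^{-\lambda/\ell_j}\to1$. The left sides are bounded and equicontinuous in $\rho$ on compact subsets of $(0,1]$. Therefore any subsequential limit $\mathcal S$ satisfies
\begin{equation}\label{eq:limit}
\mathcal S(X)'=\sum_{\{X_1,X_2\}}\hat U(\rho k_{X_1})\,\mathcal S(X_1u)\,\mathcal S(X_2v),\qquad|\mathcal S(X)|\lesssim\mu^{3-2p},
\end{equation}
where $k_{X_1}$ is the total momentum of $X_1$. The tree sums also satisfy \eqref{eq:limit}, because differentiating the factor of an edge cuts the tree at that edge. It remains to match the two solutions as $\rho\to0$, that is, as $\mu\to\infty$.

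Let $p=2$. By symmetry, \eqref{eq:mom}, \eqref{eq:settled} and \eqref{eq:mu},
\[
\mu\,\mathcal S=1-\lambda/\mu+O(\rho^2|k|^2)+O\bigl((\lambda/\mu)^{4/3}\bigr).
\]
Since $\rho^2\mu\to0$, it follows that $1/\mathcal S-\mu\to\lambda$. By \eqref{eq:limit}, $(1/\mathcal S-\mu)'=1-\hat U(\rho k)$. Thus $\mathcal S=G_\rho$.

For $p=3$ the equation is linear, so the ratio of $\mathcal S$ to the tree value does not depend on $\rho$. By the same moment bounds and H\"older's inequality, both are asymptotic to $\mu^{-3}$ as $\rho\to0$. The ratio is therefore one.

For $p\ge4$, induction on $p$ shows that the difference $\mathcal R$ of the two solutions satisfies $|\mathcal R'|\le p|\mathcal R|/\mu$. Running Gronwall's inequality from a small $\rho$ multiplies $\mathcal R$ by at most $\mu^p$. Since $\mu^p\mu^{3-2p}\to0$, we get $\mathcal R=0$.
\end{proof}

We have $G_1(k,\lambda)=\int_0^\infty e^{-\sigma(1+\psi_1(k)+\lambda)}d\sigma$. By the continuity theorem, the proposition at $\rho=1$ is thus a joint weak convergence of positions and distances. In the limit, each edge of the tree has an independent mean-one exponential length $\sigma$ and a displacement with characteristic function $e^{-\sigma\psi_1}$. The distances are those of the tree.

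\subsection{Two clusters}

\begin{lemma}\label{lem:T}
Let $X_1,X_2$ be nonempty, let $|Y|\ge2$, and let $p=|X_1|+|X_2|+|Y|$. Along a vanishing sequence, at scale $r=\rho r_j$ and for fixed momenta and weights,
\[
\sums e^{i\sum k_i\cdot x_i/r_j}J(u-v)\,T(X_1u|X_2v|Y)=o(\chi^2n^{p-2}).
\]
The sum of the absolute values of the terms is $O(\chi^2n^{p-2})$.
\end{lemma}

\begin{proof}
The last claim follows from \eqref{eq:Tdom} and \eqref{eq:mom}. For the first, average the pinned point over a cube of side $r$. By \eqref{eq:Tdom} and \eqref{eq:mom}, we may restrict all points to $B_{\Lambda r}$, at a cost that is a small multiple of $\chi^2n^{p-2}$ when $\Lambda$ is large.

Next, replace the exponential and the indicator $\mathbf 1\{|u-v|\le r\}$ by functions that are constant on products of cubes of side $r/\Lambda$. The cost is again small for large $\Lambda$, uniformly for large $j$. For the indicator, this is because $u$ and $v$ belong to different factors in each term of \eqref{eq:Tdom}, so that $u-v$ is uniformly distributed.

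The averaging and the kernel $J$ each give a factor $r^{-d}$. Since $n^4r^{-2d}=\gamma^2\chi^2$, it now suffices to prove that
\begin{equation}\label{eq:Tgoal}
\Bigl|\sum T(X_1u|X_2v|Y)\Bigr|\lesssim n^{p+2}\gamma^{-3/2}
\end{equation}
when each of the $p+2$ points ranges over its own set of diameter $O(r)$.

Let $p_1,p_2,p_3\ge2$ be the lengths of the three tuples. Let $\Xi_i=\sum_AF_i(A)$ be the sum of $n^{-p_i}w$ over the positions of the $i$th tuple. Define $\Xi_{ij}=\sum_AF_i(A)F_j(A)$, and $\Xi_{123}$ similarly. Inclusion--exclusion over coinciding clusters shows that the sum in \eqref{eq:Tgoal}, divided by $n^{p+2}$, equals
\[
\E\prod_{i=1}^3(\Xi_i-\E\Xi_i)-\operatorname{Cov}(\Xi_{12},\Xi_3)-\operatorname{Cov}(\Xi_{13},\Xi_2)-\operatorname{Cov}(\Xi_{23},\Xi_1)+2\,\E\Xi_{123}.
\]
Lemma~\ref{lem:poisson} applies to each of these variables. By \eqref{eq:mom}, each has $\nu_k\lesssim r^d\chi/n^2=1/\gamma$. The first term is therefore $O(\gamma^{-3/2})$ by H\"older's inequality, and the others are $O(\gamma^{-1})$.
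\end{proof}

Let $\mathbb T(X|Y)$ be the set of trees in $\mathbb T(XY)$ that have an edge separating $X$ from $Y$.

\begin{proposition}\label{prop:two}
Let $|X|,|Y|\ge2$ and $p=|X|+|Y|$, with no weights between $X$ and $Y$. Along a vanishing sequence, at scale $\rho r_j$,
\[
\frac1{\chi_jn_j^{p-2}}\sums e^{i\sum k_i\cdot x_i/r_j}\,D(X|Y)\longrightarrow\sum_{\mathbb T(X|Y)}\prod_eG_\rho(k_e,\lambda_e).
\]
\end{proposition}

\begin{proof}
Pass to a subsequential limit $\mathcal D$ in the integrated form of \eqref{eq:Dflow}. The terms containing $T$ vanish by Lemma~\ref{lem:T} and dominated convergence. The terms containing $L_X$ or $L_Y$, and the error in factorizing $\tau(Xu|Yv)$, are $O(\gamma\chi^2n^{p-2})$. Hence
\[
\mathcal D(X|Y)'=\hat U(\rho k_X)\,\mathcal S(Xu)\,\mathcal S(Yv)+\sum_{(X_1,X_2)}\hat U(\rho k_{X_2})\,\mathcal D(X_1u|Y)\,\mathcal S(X_2v)+(X\lra Y).
\]
The sum is now over ordered partitions, and the last term is that sum with $X$ and $Y$ exchanged.

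The claimed limit solves this equation: cutting the separating edge gives the first term, and cutting any other edge gives one of the remaining terms. Both solutions are $O(\mu^{3-2p})$, by Lemma~\ref{lem:basic}. The terms with $|X_2|\ge2$ involve fewer than $p$ points, and they are absent when $p=4$. So, by induction on $p$, the difference again satisfies $|\mathcal R'|\le p|\mathcal R|/\mu$. It vanishes as before, since $p\ge4$.
\end{proof}

\subsection{Proof of the key formulas}

Write $G(k)=G_1(k,0)$, so that $G(0)=1$ and $G(k)\asymp(1+|k|)^{-d/3}$. For $p=3,4$ let
\[
I_p=\int_{\R^d}\hat U(k)\,G(k)^p\,\frac{dk}{(2\pi)^d}.
\]
These integrals converge because $\hat U$ and $G^p$ are in $L^2$. The function $G^4$ is an integrable, positive characteristic function. The corresponding density is therefore continuous and positive at $0$, and so $I_4>0$.

\begin{proposition}\label{prop:key}
Along a vanishing sequence, $(\log V)'/(\gamma\chi)\to-6I_4$ at the scale $r_j$. If the sequence is settled, then $(\log Z)'/(\log V)'\to b$, with $b$ as in \eqref{eq:b}.
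\end{proposition}

\begin{proof}
We evaluate the terms of \eqref{eq:VZ}. In every limit below, the displacement tested against $J$ has an absolutely continuous law. Weak convergence therefore allows us to replace $r^dJ$ by $U$.

\emph{Step 1: the volume.} By \eqref{eq:Dcond}, $\chi\hE\fa=\sum^*J(x-y)D(xx'|yy')$. There is one tree in $\mathbb T(xx'|yy')$, and its path from $x$ to $y$ has three edges. Similarly, $\chi\hE[|\C|\fa]=\sum^*J(x-y)D(xx'x''|yy')$. Here there are three trees, and the path has three edges in one of them and four in the other two. By Proposition~\ref{prop:two} and Parseval's identity,
\[
\frac{\hE\fa}{\gamma\chi}\to I_3,\qquad\frac{\hE[|\C|\fa]}{n\gamma\chi}\to I_3+2I_4 .
\]
This proves the first claim.

\emph{Step 2: long paths are more often blocked.} Put the weight $\lambda/\ell$ on the pair $(x,x')$. Proposition~\ref{prop:two} gives
\[
\frac{\hE[e^{-\lambda\dd/\ell}\fa]}{\gamma\chi}\to\frac1{1+\lambda}\int\hat U(k)\,G_1(k,\lambda)\,G(k)^2\frac{dk}{(2\pi)^d}.
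\]
The derivative of the right side at $\lambda=0$ is $-(I_3+I_4)$. For $x\ge0$ we have $0\le x-(1-e^{-\lambda x})/\lambda\le\lambda^{1/6}x^{7/6}$. Moreover $\hE[(\dd/\ell)^{7/6}\fa]\lesssim\gamma\chi$, by \eqref{eq:settled}, Lemma~\ref{lem:loss} and H\"older's inequality. We may therefore let $\lambda\to0$ after $j\to\infty$, and we find
\[
\frac{\hE[\dd\,\fa]}{\ell\gamma\chi}\to I_3+I_4 .
\]

\emph{Step 3: loops shorten paths.} Write $\dd_{xy}=\dd(x,y)$. We claim that $\dd(0,z)-\dd^{+uv}(0,z)=\Delta+O(1)$, where
\[
\Delta_{\rm ch}=\bigl(\dd_{0z}-\min(\dd_{0u}+\dd_{vz},\,\dd_{0v}+\dd_{uz})\bigr)_+,\qquad
\Delta_{\rm res}=\frac{(\dd_{0v}+\dd_{uz}-\dd_{0u}-\dd_{vz})^2}{4\,\dd_{uv}},
\]
with $0/0=0$. For the graph distance this is clear. For the resistance, the rank-one update formula for the Laplacian gives the same expression with denominator $4(\dd_{uv}+1)$, unless the edge was already open. The numerator is at most $4\min(\dd_{uv},\dd_{0z})^2$, so in both cases the error is at most $1$.

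The function $\Delta$ is continuous and homogeneous of degree one in the distances, and $\Delta\le\dd_{0z}$. By \eqref{eq:settled} and H\"older's inequality, $\hE[(\dd/\ell)^{7/6}|\C|^2]\lesssim n^2$. This gives the uniform integrability needed to apply Proposition~\ref{prop:one} to the four points $0,z,u,v$.

On the tree that pairs $0$ with $z$ we have $\Delta=0$. The other two trees contribute equally, which cancels the factor $\frac12$ in $\mathcal L$. In either of them, let $\sigma$ be the length of the path from $u$ to $v$, and $\theta\sigma$ the length of its middle edge. Then
\[
\Delta=\sigma\varphi(\theta),\qquad\varphi_{\rm ch}(\theta)=(2\theta-1)_+,\qquad\varphi_{\rm res}(\theta)=\theta^2 .
\]
Lebesgue measure on the three edge lengths of this path has image $\sigma^2(1-\theta)\,d\sigma\,d\theta$. Therefore
\[
\frac{\hE\mathcal L}{\ell\gamma\chi}\to\int\hat U(k)\int_0^\infty\sigma^3e^{-\sigma/G(k)}d\sigma\,\frac{dk}{(2\pi)^d}\;\int_0^1\varphi(\theta)(1-\theta)\,d\theta
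=6I_4\int_0^1\varphi(\theta)(1-\theta)\,d\theta .
\]
The last integral is $\frac1{24}$ for the graph distance and $\frac1{12}$ for the resistance.

\emph{Step 4: conclusion.} The final term of \eqref{eq:VZ} is $O(\chi/\ell)=o(\gamma\chi)$. By Steps 1 and 2, the first term of $(\log Z)'/(\gamma\chi)$ tends to $-2I_4$. So the limit of $(\log Z)'/(\log V)'$ is $\frac13+\frac1{24}=\frac38$ for the graph distance, and $\frac13+\frac1{12}=\frac5{12}$ for the resistance.
\end{proof}

\section{The critical trajectory}\label{sec:crit}

We now show that Proposition~\ref{prop:key} applies at all large scales of the critical model. The sign of $(\log V)'$ keeps $g$ small, so regularity can only be lost through the condition on $\chi m$. A shooting argument finds a value of $\beta$ for which this never happens, and that value is $\beta_c$. We then show that large scales are settled and bound the lower tail of $\dd$.

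\subsection{All scales are regular}

Let $\fM(h)=\E[1-e^{-h|\C|}]$, computed in $\omega_\infty$, and let $\fM_r(h)$ be the same quantity in $\omega_r$.

\begin{proposition}\label{prop:crit}
Let $\eps\ge0$ be small enough and $\beta=\beta_c$. Then every $r\ge r_0$ is regular. For all large $r$ we have $g\asymp\eps$ if $\eps>0$, and $g\asymp1/\log r$ if $\eps=0$. Moreover, for all large $r$,
\begin{equation}\label{eq:mag}
\fM(1/n)\lesssim\chi/n\lesssim\bP_{\beta_c}(|\C|\ge n/2).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a barrier for $g$.} We have $dt/d\log r\asymp1/\chi$ at regular scales. By Lemma~\ref{lem:mom}, Proposition~\ref{prop:key} and compactness, there are $g_1,\eps_1,r_1,c,C>0$ such that
\begin{equation}\label{eq:gflow}
\eps-Cg\le\frac{d\log g}{d\log r}\le\eps-cg
\end{equation}
at every regular scale $r\ge r_1$ with $g\le g_1$ and $\eps\le\eps_1$. We may decrease $g_1$, and we do so until $g\le g_1$ implies $\delta<1/100$ at regular scales.

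By Theorem~\ref{thm:H} there is $r_2\ge r_1$ with $g(r_2)<g_1$ at $(0,\beta_0)$. By continuity there are $\beta^-<\beta_0<\beta^+$ and $0<\eps_2<\min(\eps_1,cg_1)$ such that, on $[0,\eps_2]\times[\beta^-,\beta^+]$, we have $g(r_2)<g_1$ and \eqref{eq:reg} holds strictly up to $r_2$. By \eqref{eq:gflow}, $g$ then cannot reach $g_1$ at any later regular scale. So either every scale is regular, or $\chi m$ reaches $2$ or $\frac12$ at a first scale. We call these last two outcomes the upper and lower exits.

\emph{Step 2: if there is no exit, then $\beta=\beta_c$.} In this case $\chi\to\infty$, so $\beta\ge\beta_c$ by sharpness of the phase transition \cite{AB}. Integrating \eqref{eq:first} from $r\ge r_2$ to $\infty$ gives $\chi m\le1+Cg_1$.

Take $h=c_0/n$, with $c_0$ a small constant. By Lemma~\ref{lem:mom},
\[
\frac{\fM_r(h)}h\le\chi-\frac{hS_3}2+\frac{h^2S_4}6\le\Bigl(1-\frac{c_0}4\Bigr)\chi .
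\]
For fixed $h$, conditioning on $\C$ gives $\fM_r'\le\E[|\C|e^{-h|\C|}]\,\fM_r\le\fM_r^2/h$. Hence $h/\fM\ge h/\fM_r-m\gtrsim1/\chi$, provided $g_1$ was chosen small compared with $c_0$. By concavity of $\fM$, this is the first bound in \eqref{eq:mag}. Since $\chi/n\to0$, there is no infinite cluster, and so $\beta=\beta_c$.

For the second bound in \eqref{eq:mag}, the Paley--Zygmund and Markov inequalities give $\hP(n/2\le|\C|\le Cn)\ge c$.

\emph{Step 3: shooting.} By \eqref{eq:first}, $(\chi m)'=m\chi'-\chi$ is positive when $\chi m=2$ and negative when $\chi m=\frac12$. Each exit therefore occurs on a relatively open set of parameters.

At $\eps=0$, both $\beta^+$ and $\beta^-$ exit, by Step 2. Since $\chi m$ increases with $\beta$, comparison with $\beta_0$ shows that $\beta^+$ takes the upper exit and $\beta^-$ the lower one. The same then holds for small $\eps$. As $[\beta^-,\beta^+]$ is connected, some $\beta$ in it has no exit, and this $\beta$ is $\beta_c$. The bounds on $g$ follow from \eqref{eq:gflow}.
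\end{proof}

From now on $\beta=\beta_c$ and $\eps\ge0$ is small.

\subsection{The mass and distance scales}

\begin{proposition}\label{prop:scales}
There is $r_3=r_3(\eps)$ such that all scales $r\ge r_3$ are settled and
\begin{equation}\label{eq:ellgrowth}
M^{0.95}\le\ell/\ell_-\le M^2\qquad\text{for }r_3\le r_-\le r .
\end{equation}
If $\eps>0$, then $\log n/\log r\to2\alpha-\eps/2$, and
\[
\limsup_{r\to\infty}\Bigl|\frac{\log\ell}{\log r}-\Bigl(\alpha-\frac{b\eps}2\Bigr)\Bigr|=o(\eps)\qquad\text{as }\eps\downarrow0 .
\]
If $\eps=0$, then $n\asymp r^{2\alpha}(\log r)^{-1/2}$ and $\ell=r^\alpha(\log r)^{-b/2+o(1)}$.
\end{proposition}

\begin{proof}
We first show that $\ell\chi^{-0.95}$ is unbounded. Let $\phi_r(\lambda)=\hE[1-e^{-\lambda\dd}]$. By \eqref{eq:flow} and \eqref{eq:first},
\[
\phi'\ge\chi\bigl(\phi(1-\phi)-2\delta\bigr).
\]
Fix $M$ with $M/8\ge M^{0.96}$. By Proposition~\ref{prop:crit}, $\delta$ is eventually as small as we wish in terms of $M$, if $\eps$ is small. Suppose that $\phi_{r_-}(\lambda)\ge\frac12$ at a large scale $r_-$. Concavity gives $\phi_{r_-}(8\lambda/M)\ge4/M$. Comparison with the logistic equation then gives $\phi_r(8\lambda/M)\ge\frac12$ at the scale $r$ where $\chi=M\chi_-$. We can start this iteration with a large $\lambda$, because $\phi_r(\infty)=1-1/\chi$. Since $\phi(\lambda)\le\lambda\ell$, the claim follows.

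There are thus arbitrarily large scales at which $\ell=\ell^*$. At large settled scales, \eqref{eq:settled} gives $0.96\le d\log\ell/d\log\chi\le2$. So $\ell\chi^{-0.95}$ keeps increasing from such a scale onwards. This proves the first sentence.

By Proposition~\ref{prop:crit}, $\gamma\ell\to\infty$ as $r\to\infty$, and $\limsup_r\gamma\lesssim\eps$. Hence, if $\eps_j\to0$ and $r_j$ grows fast enough, some subsequence is a settled vanishing sequence. Proposition~\ref{prop:key} now shows that
\[
\limsup_{r\to\infty}\Bigl|\frac{(\log Z)'}{(\log V)'}-b\Bigr|
\]
tends to $0$ with $\eps$, and vanishes at $\eps=0$. The function $V=g^{1/2}r^{-\eps/2}$ eventually decreases, and it tends to $0$. So the same statement holds for $\log Z/\log V$. It remains to substitute in $n=V\chi^2$ and $\ell=Z\chi$, using $\chi\asymp r^\alpha$.
\end{proof}

\subsection{Lower tails}

A large old cluster receives many new edges, but nearly all of them lead to dead ends. The following notion singles out those that matter. Let $A$ be a finite union of old clusters. A \emph{link} of $A$ is a self-avoiding open path with two distinct endpoints in $A$ and no other vertex in $A$, whose first and last edges are new. Given $A$, there is a link from $u$ to $v$ with probability at most $\Gamma(u-v)$.

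\begin{lemma}\label{lem:ports}
Let $A$ be the old cluster of $0$, and let $\Pi\subset A$ be a nonempty set containing the endpoints of all links of $A$. Let $\tilde A$ consist of $A$ and the components of $\C\setminus A$ adjacent to $A\setminus\Pi$. Then $\Pi$ separates $0$ from $\C\setminus\tilde A$, and for $z\in\C\setminus\tilde A$,
\[
\dd(0,z)\ge\dd(0,\Pi)\ge|\Pi|^{-1}\min_{u\in\Pi}\dd_-(0,u).
\]
Here $\dd(0,\Pi)$ is the distance, or the effective resistance, from $0$ to the set $\Pi$.
\end{lemma}

\begin{proof}
A component of $\C\setminus A$ adjacent to $u\in A\setminus\Pi$ is adjacent to no other vertex of $A$. Also, no new edge joins such a $u$ to another vertex of $A$. This proves the separation, and shows that $\dd(0,\Pi)$ can be computed in the old cluster. For the resistance, the last inequality holds because the conductance from $0$ to $\Pi$ is at most the sum of the conductances from $0$ to the points of $\Pi$.
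\end{proof}

\begin{lemma}\label{lem:lower}
After increasing $r_3$, there are $c,C>0$, which may depend on $\eps$, such that
\[
f(x):=\sup_{r\ge r_3}\hP(\db\le x\ell)\le Cx^c\qquad\text{for all }x>0 .
\]
\end{lemma}

\begin{proof}
The idea is that a short distance is visible near both $0$ and $z$. We claim that, with a constant independent of $\eps$,
\begin{equation}\label{eq:square}
f(xM^{-4})\lesssim M^{-1}+M^{1/2}f(x)^2\qquad\text{for }M>1\text{ and }x\le1/\ell(r_3).
\end{equation}
If $\chi(r)<M\chi(r_3)$, then $xM^{-4}\ell<1\le\db$ by \eqref{eq:ellgrowth}, and there is nothing to prove. Otherwise choose $r_-$ with $\chi=M\chi_-$, and put $\Lambda=M^{1/8}$.

Let $A$ and $A'$ be the old clusters of $0$ and $z$. We have $\hP(A=A')=1/M$. By \eqref{eq:Gamma} and \eqref{eq:mom}, $\hP(|A|\vee|A'|>\Lambda n_-)\lesssim1/M$. Exclude these events.

Let $\Pi\subset A$ and $\Pi'\subset A'$ be the sets of endpoints of links of $A\cup A'$. Since $0\lra z$, some link crosses from $A$ to $A'$. Lemma~\ref{lem:ports} applies to $\Pi$, with $z\notin\tilde A$, and symmetrically to $\Pi'$. Suppose that $\db(0,z)\le xM^{-4}\ell$. Then either $|\Pi||\Pi'|>M^2$, or there are $u\in\Pi$ and $u'\in\Pi'$ with $\db_-(0,u)\le H$ and $\db_-(z,u')\le H$, where $H=x\ell_-$.

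Fix $A$, $A'$, $u$ and $u'$, and take a crossing link, a link at $u$ and a link at $u'$. Say that two links meet if they share an edge or an interior vertex. If the last two meet, then $u$ is linked to $u'$. Otherwise, if the link at $u$ meets the crossing link, reroute the crossing link to start at $u$ and discard the link at $u$. Then do the same at $u'$. The links that remain are edge-disjoint. By the BK inequality and \eqref{eq:Gamma},
\[
\bP(0\lra z,\,u\in\Pi,\,u'\in\Pi'\mid A,A')\lesssim\sum_{v\in A,\,v'\in A'}\Gamma(v-v')\Bigl(\mathbf 1_{v=u}+\frac\Lambda{n_-}\Bigr)\Bigl(\mathbf 1_{v'=u'}+\frac\Lambda{n_-}\Bigr).
\]
Sum over the $u$ and $u'$ within $\db_-$-distance $H$ of $0$ and $z$. For fixed $v,v'$ the result is a product of increasing functions of two distinct clusters, so its mean is at most the product of the means. Summing over $v,v',z$, the $\hP$-expected number of such pairs in $\Pi\times\Pi'$, off the excluded events, is
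\[
\lesssim\hE_-\Bigl[\mathbf 1\{\db\le H\}\Bigl(1+\frac{\Lambda|\C|}{n_-}\Bigr)\Bigr]^2\lesssim\Lambda^4f(x)^2+M^{-1}.
\]
In the last step we split according to whether $|\C|\le\Lambda n_-$. With $H=\infty$ the same computation bounds the mean of $|\Pi||\Pi'|$ by $C\Lambda^2$. This proves \eqref{eq:square}.

Let $\theta_0$ be a small constant. By Proposition~\ref{prop:one} with $p=2$, the law of $\dd/\ell$ under $\hP$ is close to exponential when $\eps$ is small and $r$ is large. So, after increasing $r_3$, we have $f(x_0)\le\theta_0$ for some $0<x_0\le1/\ell(r_3)$. Put $\theta_{i+1}=\theta_i^{5/4}$ and $x_{i+1}=x_i\theta_i^{16/3}$. Applying \eqref{eq:square} with $M=\theta_i^{-4/3}$ shows by induction that $f(x_i)\le\theta_i$. Since $\log(x_0/x_{i+1})\lesssim\log(1/\theta_i)$, the lemma follows.
\end{proof}

\section{Consequences for the incipient infinite cluster: volume growth and return probabilities}\label{sec:rw}

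It remains to transfer the scales $n$ and $\ell$ to the IIC. We compare the conditioning $|\C|\ge N$ with a connection to a sparse set of ghost vertices. Under the latter conditioning, the cluster of $0$ in $\omega_r$ is dominated in law by the size-biased one, and it communicates with the rest of the graph through a bounded number of points. Standard resistance arguments, in the spirit of \cite{BJKS,KM}, then give the return probability. In this section constants may depend on $\eps$.

\subsection{A deterministic heat kernel lemma}

On a finite connected graph containing $0$, write $q_s=p_s/\deg(0)$, and let $R$ denote effective resistance.

\begin{lemma}\label{lem:heat}
Let $S$ be a nonempty set with $R(0,y)\le H$ for all $y\in S$. Then $q_s\le2/|S|+H/s$. Suppose in addition that $\Pi$ separates $0$ from the complement of a set $\tilde A$, and that $R(0,\Pi)\ge16\max(H,s/|S|)$. Then $q_s\ge\big(16\sum_{y\in\tilde A}\deg y\big)^{-1}$.
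\end{lemma}

\begin{proof}
Let $\mathcal E$ be the Dirichlet form, $P_s$ the semigroup, and $\|\cdot\|$ the norm of $L^2(\deg)$. Recall that $|f(0)-f(y)|^2\le R(0,y)\mathcal E(f)$. Let $q_s(\cdot)$ be the heat kernel density from $0$. The spectral theorem gives $\mathcal E(q_s(\cdot))\le q_s/s$. Some $y\in S$ has $q_s(y)\le1/|S|$. Thus $q_s\le1/|S|+(Hq_s/s)^{1/2}$, which gives the upper bound.

Let $f$ be the potential equal to $1$ at $0$ and to $0$ on $\Pi$. It vanishes off $\tilde A$, and $\mathcal E(f)=1/R(0,\Pi)$. We have $\mathcal E(P_sf)\le\mathcal E(f)$ and $\|P_sf-f\|^2\le s\mathcal E(f)$. So for some $y\in S$, each of
\[
|f(0)-f(y)|,\qquad|f(y)-P_sf(y)|,\qquad|P_sf(y)-P_sf(0)|
\]
is at most $\frac14$. Hence $\frac1{16}\le(P_sf(0))^2\le q_{2s}\|f\|^2\le q_s\|f\|^2$.
\end{proof}

\subsection{The cluster at a given scale}

Write $\ell_{\rm res}$ for the scale $\ell$ of the resistance. For either metric, $B(\cdot)$ denotes its balls and $\ell$ its scale.

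\begin{proposition}\label{prop:IIC}
IIC measures exist. Under each of them, for all large $r$ and all $x\ge1$, with probability at least $1-Cx^{-c}$,
\begin{equation}\label{eq:IIC}
|B(x\ell)|\ge\frac nx,\qquad|B(\ell)|\le x^{15}n,\qquad x^{-15}\le n\,q_{n\ell_{\rm res}}\le3x .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: ghosts.} Declare each vertex a ghost, independently, with probability $1-e^{-h}$, where $h=1/N$. Let $\mathbb Q$ be the law conditioned on $\C$ containing a ghost, an event of probability $\fM(h)$. By \eqref{eq:mag}, $\fM(1/N)\lesssim\bP_{\beta_c}(|\C|\ge N)$. Hence
\[
\bP_{\beta_c}(E\mid|\C|\ge N)\lesssim\mathbb Q(E,\,|\C|\ge N)
\]
for all events $E$ depending on the edges. By the BK inequality, a given connected graph $F\ni0$ with $k$ vertices satisfies
\begin{equation}\label{eq:Qopen}
\mathbb Q(F\text{ is open})\le k\,\bP_{\beta_c}(F\text{ is open}).
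\end{equation}
The right side is summable over self-avoiding paths of any given length. This gives tightness in the local topology.

We also need to control degrees. The expected number of open trees on $k$ vertices containing $0$ is at most $C^k$. The number of further open edges touching such a tree is a sum of independent Bernoulli variables with mean at most $Ck$. By a Chernoff bound and \eqref{eq:Qopen}, with $\mathbb Q$-probability at least $1-Ce^{-k}$ every connected set of $k$ vertices containing $0$ has total degree at most $Ck$.

\emph{Step 2: the old cluster.} Fix $r$. The old edges are now those of $\omega_r$, and all other edges of $\omega_\infty$ are new. The bound $\|\Gamma\|_\infty\lesssim n^{-2}$ persists by monotone convergence. Let $A$ be the old cluster of $0$. Call $u\in A$ an \emph{exit} if it is a ghost, or if a new edge at $u$ starts a path off $A$ to a ghost. Since $\fM(h)/h\to\infty$, for large $N$ a given $u$ is an exit with conditional probability at most
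\[
h+m\fM(h)\lesssim\fM(h)/\chi .
\]
So the $\mathbb Q$-law of $A$ is at most a constant times the $\hP$-law of $\C$.

By \eqref{eq:mag} and \eqref{eq:growth},
\begin{equation}\label{eq:mag2}
\fM\Bigl(\frac1{xn}\Bigr)\lesssim\frac\chi n\,x^{-1/3}\quad(x\ge1),\qquad
\fM\Bigl(\frac xn\Bigr)\lesssim\frac\chi n\,x^{2/3}\quad(1\le x\le2n).
\end{equation}
Thus $\hP(|\C|\le2n/x)\lesssim(n/x\chi)\fM(x/n)\lesssim x^{-1/3}$, the event being empty for $x>2n$. By Markov's inequality, the $\hP$-probability that half of the cluster is at distance at least $x\ell$ from $0$ is at most $2/x$. Therefore, with $\mathbb Q$-probability $1-O(x^{-1/3})$,
\begin{equation}\label{eq:S}
|A|\le xn\qquad\text{and}\qquad|S|\ge n/x,
\end{equation}
where $S$ is the set of points of $A$ whose distance from $0$ in the old cluster is less than $x\ell$.

\emph{Step 3: how the old cluster is attached.} Let $\Pi$ consist of the exits and the endpoints of links of $A$, and define $\tilde A$ as in Lemma~\ref{lem:ports}. If $u\in\Pi$ is not an exit, its link shares no edge with any path from an exit to a ghost off $A$. By the BK inequality,
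\[
\bP(u\in\Pi,\ \C\text{ contains a ghost}\mid A)\lesssim\frac{\fM(h)}\chi\Bigl(1+\frac{|A|^2}{n^2}\Bigr).
\]
Summing over $u$ shows that $|\Pi|$ has bounded mean under $\mathbb Q$. Summing instead over the $u$ with old distance $\db(0,u)\le\ell/x$, and using Cauchy--Schwarz and Lemma~\ref{lem:lower}, shows that $\Pi$ contains such a point with probability $O(x^{-c})$.

The components forming $\tilde A\setminus A$ contain no ghost, so they too are disjoint from the paths to ghosts. Given $A$, the components attached to $A$ by new edges have total size above $xn$ with probability $O\bigl(m|A|\,\fM(1/xn)\bigr)$. This follows from Markov's inequality after truncating each size at $xn$. The BK inequality and \eqref{eq:mag2} now give $\mathbb Q(|\tilde A\setminus A|>xn)\lesssim x^{-1/3}$. By Lemma~\ref{lem:ports} and the degree bound of Step 1, on $\{|\C|\ge N\}$ and outside an event of $\mathbb Q$-probability $O(x^{-c})$,
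\begin{equation}\label{eq:Pi}
\dd(0,\Pi)\ge\frac1x\Bigl(\frac\ell x-1\Bigr),\qquad\sum_{y\in\tilde A}\deg y\le Cxn .
\end{equation}

\emph{Step 4: assembling.} We may assume that $x$ is large. Use \eqref{eq:S} at the scale $r$, and \eqref{eq:Pi} at the later scale where the susceptibility is $x^6\chi$. By \eqref{eq:ellgrowth} and \eqref{eq:growth}, the sets $\Pi$ and $\tilde A$ at the later scale satisfy
\[
\dd(0,\Pi)\ge x^3\ell,\qquad\sum_{y\in\tilde A}\deg y\le x^{14}n .
\]
Hence $S\subset B(x\ell)$ and $B(\ell)\subset\tilde A$. Lemma~\ref{lem:heat} with $H=x\ell_{\rm res}$ and $s=n\ell_{\rm res}$ gives the remaining bounds in \eqref{eq:IIC}. So \eqref{eq:IIC} holds with the required probability under $\bP_{\beta_c}(\,\cdot\mid|\C|\ge N)$, for all large $N$.

Finally, we let $N\to\infty$ using the portmanteau theorem. The lower volume bound is witnessed by a connected subgraph with at most $xn$ vertices, which is a local event. Distances are infima over finite subgraphs, so the upper volume bound is a closed event. The quantity $q_s$ is continuous in the local topology.
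\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:AO} and~\ref{thm:vol}]
Apply Proposition~\ref{prop:IIC} at the scales where $\chi=2^i$, with $x=i^{2/c}$. By the Borel--Cantelli lemma, \eqref{eq:IIC} holds almost surely for all large $i$. Between consecutive scales $n$ and $\ell$ change by bounded factors, and $|B(k)|$ and $p_s$ are monotone. It follows that $\log|B(k)|/\log k$ has the same upper and lower limits as $\log n/\log\ell$. Likewise, $-2\log p_s/\log s$ has those of $2\log n/\log(n\ell_{\rm res})$.

By Proposition~\ref{prop:scales}, both limits of $\log n/\log\ell$ are
\[
\frac{2\alpha-\eps/2}{\alpha-b\eps/2}+o(\eps)=2-\frac{3(1-2b)}{2d}\,\eps+o(\eps).
\]
Taking $b=\frac38$ and $b=\frac5{12}$ gives Theorem~\ref{thm:vol}. The function $y\mapsto2y/(1+y)$ has value $\frac43$ and derivative $\frac29$ at $y=2$. So the upper and lower spectral dimensions are
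\[
\frac43-\frac29\cdot\frac\eps{4d}+o(\eps)=\frac43-\frac\eps{18d}+o(\eps).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
At $\eps=0$, Proposition~\ref{prop:scales} gives $n=\ell^2(\log\ell)^{b-1/2+o(1)}$, where $b-\frac12$ is $-\frac18$ or $-\frac1{12}$. Hence $s=n\ell_{\rm res}$ satisfies $s=n^{3/2}(\log n)^{1/24+o(1)}$, that is, $n=s^{2/3}(\log s)^{-1/36+o(1)}$. The scales $n$ and $\ell$ are continuous in $r$ and tend to infinity. Apply Proposition~\ref{prop:IIC} with $x=\log\log r$, choosing $r$ so that $\ell=k$, $x\ell=k$ or $n\ell_{\rm res}=s$ as needed.
\end{proof}

\end{document}
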